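\documentclass[english]{smfart}

\usepackage[francais,english]{babel}
\usepackage{amssymb, smfthm}

\newtheorem{mainth}{Theorem}
\renewcommand{\themainth}{\Alph{mainth}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Order}{\mathcal{O}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}

\title[The ring of definition in Sa\"{\i}di's conjecture]
 {On the ring of definition \\ in Sa\"{\i}di's lifting conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\alttitle{Sur l'anneau de d\'efinition dans la conjecture de rel\`evement de Sa\"{\i}di}

\begin{document}

\frontmatter

\begin{abstract}
	We give an explicit ring over which a prescribed lift of a subcover
	of a cyclic cover of curves extends to a lift of the whole cover.
	The smaller ring conjectured by Sa\"{\i}di is shown to be insufficient
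	in every characteristic, and our bound on the degree is attained.
\end{abstract}
\begin{altabstract}
	Nous donnons un anneau explicite sur lequel un rel\`evement prescrit
	d'un sous-rev\^etement d'un rev\^etement cyclique de courbes
	se prolonge au rev\^etement tout entier.
	L'anneau plus petit conjectur\'e par Sa\"{\i}di ne suffit en aucune caract\'eristique,
	et notre borne sur le degr\'e est atteinte.
\end{altabstract}

\maketitle

\mainmatter

\section{Introduction}

This paper has two aims.
Both concern the ring over which a cyclic cover of curves lifts to characteristic zero
once a lift of a subcover has been prescribed.
One is to give such a ring explicitly, which we do in Theorem \ref{Thm:Main}.
The other is to decide whether the ring conjectured by Sa\"{\i}di (\cite[Conj-O-Rev]{Sai12}) suffices.
Theorem \ref{Thm:Sharp} shows that it does not.

The statements are local; see Section \ref{Sect:Prelim} for the terminology.
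Let $k$ be an algebraically closed field of characteristic $p > 0$ and $W$ its ring of Witt vectors.
Let $L / k((t))$ be a cyclic extension of degree $N$ and $M$ a subextension.
Let $R$ be a discrete valuation ring finite over $W$, with prime element $\pi$.
Suppose that we are given a lift $B = R[[Z]]$ of $M$,
that is, a cyclic cover of the open unit disc over $R$
whose special fiber is the ring of integers of $M$.
Sa\"{\i}di's conjecture has two parts.
The first says that $B$ extends to a lift of $L$ over some finite extension $R'$ of $R$.
The second says that one can take for $R'$ the smallest extension
containing a primitive $N$-th root of unity $\zeta_{N}$.

Write $p^{s}$ for the largest power of $p$ dividing $[L : M]$.
Write $m$ for the ramification break of the subextension of degree $p$ of $M$,
with $m = 0$ if there is no such subextension.
Our results are the following.

\begin{mainth}
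	\label{Thm:Main}
	Assume that $\zeta_{N} \in R$, and let $B$ be any lift of $M$ over $R$.
	\begin{enumerate}
		\item \label{Ass:Main:Point}
			If $B$ has a totally ramified point that is rational over $R$,
			then $B$ extends to $L$ over $R[\pi^{1 / p^{s}}]$.
		\item \label{Ass:Main:PrimeToP}
			If $N$ is a power of $p$, the same conclusion holds
			when $B$ has a branch point whose degree over $R$ is prime to $p$.
			In particular, it holds when $p \nmid m + 1$.
		\item \label{Ass:Main:Bound}
			In all cases, $B$ extends to $L$ over some $R'$ with
				\[
					[R' : R] \le (m + 1) p^{s}.
				\]
	\end{enumerate}
\end{mainth}

\begin{mainth}
	\label{Thm:Sharp}
	Let $p$ be any prime.
	\begin{enumerate}
		\item \label{Ass:Sharp:Unbounded}
			Let $R$ contain $\zeta_{p^{2}}$ and let $q > 1$ be a power of $p$.
			There are $L$ of degree $p^{2}$, $M$ of degree $p$ with $m + 1 = p q$,
			and a lift $B$ of $M$ over $R$,
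			such that $q$ divides $[R' : R]$ whenever $B$ extends to $L$ over $R'$.
		\item \label{Ass:Sharp:Attained}
			Let $R = W[\zeta_{p^{4}}]$ and let $d > 1$ be prime to $p$.
			There are $L$ of degree $p^{2} d$, $M$ of degree $p$,
			and a lift $B$ of $M$ over $R$,
			such that $(m + 1) p$ divides $[R' : R]$ whenever $B$ extends to $L$ over $R'$.
	\end{enumerate}
\end{mainth}

By Assertion \ref{Ass:Sharp:Unbounded} of Theorem \ref{Thm:Sharp},
the second part of the conjecture is false,
and it cannot be repaired by any finite extension depending only on $R$ and $N$.
By Theorem \ref{Thm:Main}, it can be so repaired
as soon as one totally ramified point is rational.
Even then the root of $\pi$ cannot be omitted (Proposition \ref{Prop:Root}).
Assertion \ref{Ass:Sharp:Attained} of Theorem \ref{Thm:Sharp} shows that
the bound $(m + 1) p^{s}$ is attained with $s = 1$.
We do not know whether it is attained with $s \ge 2$.
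Our proof of Theorem \ref{Thm:Main} assumes
neither the first part of Sa\"{\i}di's conjecture nor the Oort conjecture.

The paper is arranged as follows.
Section \ref{Sect:Prelim} contains a criterion for smoothness
that involves a single branch point,
and reduces Theorem \ref{Thm:Main} to one step of degree $p$.
This step is carried out in Section \ref{Sect:Proof}.
The problem there is to represent a given Kummer class on the boundary of the disc
by a function on the disc whose leading coefficient at a branch point has the valuation of $p$.
The approximate solutions turn out to form a module.
A count of lengths produces approximate solutions with the right leading coefficient,
and the fact that $k((t))$ is a $C_{1}$ field produces an exact one.
In Section \ref{Sect:Sharp}, we prove Theorem \ref{Thm:Sharp}.
In Section \ref{Sect:Global}, we translate both theorems to projective curves.

Let us place these results among earlier ones.
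Cyclic covers were lifted over $W[\zeta_{N}]$
by Sekiguchi, Oort and Suwa (\cite{SOS89}) when $p^{2} \nmid N$
and by Green and Matignon (\cite{GM98}) when $p^{3} \nmid N$.
The Oort conjecture, that every cyclic cover lifts over some ring,
was proved by Obus and Wewers (\cite{OW14}) and Pop (\cite{Pop14}).
The inductive step of \cite{OW14} extends lifts whose branch points lie in a small disc,
with no bound on the ring.
Sa\"{\i}di verified some cases of his conjecture in degree $p^{2}$ (\cite[\S 3.2]{Sai12}).
Dang studied it in degree four (\cite{Dan21})
and proved an analog in equal characteristic (\cite{Dan20}).
The closest work is that of Kalita and Ray (\cite{KR26}).
They prove the first part of the conjecture, together with a metacyclic version,
over an unspecified finite extension, and they expressly leave the second part aside.
As in \cite{GM98}, \cite{Sai12} and \cite{OW14},
we construct the new layer by multiplying a Kummer generator by a function on the base.
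The distance formula in Proposition \ref{Prop:Branch} is familiar in degree $p$ from \cite{GM99}.
Proposition \ref{Prop:Smooth} and Lemma \ref{Lem:Radius} are elementary counterparts
of estimates for Swan conductors in \cite{OW14}.
We include direct proofs of all three.


\section{Preliminaries}
\label{Sect:Prelim}

This section fixes the terminology, collects what we need on branch points,
proves the criterion for smoothness (Proposition \ref{Prop:Smooth})
and reduces Theorem \ref{Thm:Main} to Proposition \ref{Prop:Step}.


\subsection{Definitions and notation}
\label{Sect:DefNot}

Fix an algebraic closure $\Kbar$ of $\Frac W$, with valuation $v$ such that $v(p) = 1$,
and a compatible system of primitive roots of unity $\zeta_{N}$.
A \emph{coefficient ring} is the ring of integers of a finite extension of $\Frac W$ in $\Kbar$.
The letters $R_{0}$, $R$, $R'$ denote coefficient rings,
and $\pi_{0}$, $\pi$, $\pi'$ their prime elements.
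All have residue field $k$, so $[R' : R] = v(\pi) / v(\pi')$.
We write $R(x)$ for the smallest coefficient ring containing $R$ and an integral element $x$.
Put $\lambda = \zeta_{p} - 1$ and $\mu = \zeta_{p^{2}} - 1$.
Then $v(\lambda^{p}) = v(p \lambda)$ and $v(\mu^{p}) = v(\lambda)$.
For any primitive $p$-th root of unity $\xi$, the binomial theorem gives
	\begin{equation} \label{Eq:Lambda}
		(\xi - 1)^{p - 1} \equiv - p \pmod{\lambda^{p}}.
	\end{equation}

A \emph{lift} over $R$ of a cyclic extension $M / k((t))$ is an $R$-algebra $B \cong R[[Z]]$
with an action of $\Gal(M / k((t)))$
and an equivariant $k$-isomorphism of $B / \pi B$ with the ring of integers $\Order_{M}$.
By Weierstrass division, the invariants of $B$ under a subgroup
form the power series ring in the norm of $Z$,
and this ring is a lift of the corresponding subextension.
In particular the full ring of invariants is $A = R[[T]]$,
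and $B$ has an $A$-basis containing $1$.
We change the coordinate $T$ freely and write $t$ for its reduction.
We say that $B$ \emph{extends to $L$ over $R'$}
if there is a lift of $L$ over $R'$ whose ring of $\Gal(L / M)$-invariants
is isomorphic to $B \otimes_{R} R'$ as a lift of $M$.

A \emph{point} of $A$ or $B$ is a value of $T$ or $Z$ in $\Kbar$ of positive valuation.
Its \emph{degree} is its degree over $\Frac R$, and it is \emph{rational} if the degree is $1$.
A \emph{ramification point} is a point of $B$ with non-trivial stabilizer.
Its image in the disc of $A$ is a \emph{branch point} of $B$,
whose \emph{index} is the order of the stabilizer.
A \emph{totally ramified point} is a point of $A$ with only one point of $B$ above it.
(If $M = k((t))$, every point is totally ramified.)
By Weierstrass preparation, a power series that is non-zero modulo $\pi$
divides another if and only if the latter vanishes to at least the same order at every point.

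Let $\E_{A}$ be the completion of the localization of $A$ at $\pi A$.
It consists of the series $\sum_{i \in \Z} a_{i} T^{i}$ with $a_{i} \in R$
and $a_{i} \to 0$ as $i \to - \infty$.
It is a complete discrete valuation ring with prime element $\pi$ and residue field $k((t))$.
We extend $v$ to it and denote reduction by a bar.
Its formation commutes with extension of the coefficient ring.
The ring $\E_{B}$, defined in the same way, equals $B \otimes_{A} \E_{A}$
and is the unramified extension of $\E_{A}$ with residue field $M$.
Using a basis of $B$ containing $1$, we see that
	\begin{equation} \label{Eq:Intersect}
		\E_{A} \cap (B + c \E_{B}) = A + c \E_{A}
		\qquad (c \in R).
	\end{equation}

Two standard facts on such rings will be used.
If $\cF / \E$ is an unramified Galois extension,
then the invariants of $\cF / c \cF$ are $\E / c \E$, because $\cF$ has a normal basis.
If $\zeta_{p} \in R$ and $u \in \E$,
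then the equation $(1 + \lambda X)^{p} = 1 + \lambda^{p} u$, divided by $\lambda^{p}$,
reduces to $X^{p} - X = \bar{u}$ by \eqref{Eq:Lambda}.
Hence $1 + \lambda^{p} u$ is a $p$-th power in an unramified extension of $\E$,
and in $\E$ itself if $v(u) > 0$.


\subsection{Branch points of a lift}

\begin{prop}
	\label{Prop:Branch}
	Let $B$ be a lift of a cyclic extension of degree $p^{n} > 1$
	with upper ramification breaks $m_{1} < \dots < m_{n}$.
	Let $\tau$ be an element of order $p$ of the Galois group and put $\Delta = \tau(Z) - Z$.
	\begin{enumerate}
		\item \label{Ass:Branch:Delta}
			The series $\Delta$ is non-zero modulo $\pi$, and its zeros are the ramification points.
			At each zero $z$, the number $1 + \Delta'(z)$ is a primitive $p$-th root of unity.
		\item \label{Ass:Branch:Number}
			There are $m_{n} + 1$ branch points, of which $m_{1} + 1$ are totally ramified.
		\item \label{Ass:Branch:Distance}
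			If $x$ is a branch point of index $e$, then
			$\sum_{x' \ne x} v(x - x') = v(e \lambda)$,
			where $x'$ runs through the other branch points.
	\end{enumerate}
\end{prop}

\begin{proof}
	\ref{Ass:Branch:Delta}.
	The action on $B / \pi B$ is faithful, and every non-trivial subgroup contains $\tau$.
	In characteristic zero, the stabilizer of a point acts faithfully on the tangent space.

	\ref{Ass:Branch:Number}.
	Let $Q(T) = \prod_{x} (T - x)$, the product over the branch points.
	The elements $Q$ and $\Delta \cdot d T / d Z$ of $B$ are non-zero modulo $\pi$.
	Both vanish to order $e$ above a branch point of index $e$, and nowhere else.
	Hence their ratio is a unit.
	Let $\Gamma_{i}$ be the lower ramification groups of the special fiber and $\ell$ the last lower break.
	Comparing orders modulo $\pi$ and using the formula for the different
	(\cite[Chapter IV, \S\S 1, 3]{Ser79}), we get
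		\[
				p^{n} \deg Q
			=
				(\ell + 1) + \sum_{i = 0}^{\ell} (|\Gamma_{i}| - 1)
			=
				p^{n} (m_{n} + 1).
		\]
	The totally ramified points are the branch points of the subcover of degree $p$.

	\ref{Ass:Branch:Distance}.
	The value of the unit $Q / (\Delta \cdot d T / d Z)$ at a point $z$ above $x$
	is $Q'(x) / (e \Delta'(z))$.
\end{proof}


\subsection{A criterion for smoothness}

\begin{prop}
	\label{Prop:Smooth}
	Let $B = R[[Z]]$ with $\zeta_{p} \in R$, and let $0 \ne \Phi \in B$.
	Let $S = \prod_{z} (Z - z)$, the product over the points
	at which the order of $\Phi$ is prime to $p$, and let $z$ be one of them.
	Assume that the integral closure $C$ of $B$ in $(\Frac B)(\Phi^{1 / p})$
	is unramified above the prime $\pi B$.
	Then
		\[
			v(S'(z)) \ge v(\lambda^{p}).
		\]
	If equality holds, then $C$ is a power series ring in one variable over $R$.
\end{prop}

\begin{proof}
	The ring $C$ is normal of dimension two, so it is free of rank $p$ over $B$.
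	For $R' \supset R$, the ring $C \otimes_{R} R'$ is free over $B \otimes_{R} R'$,
	unramified above $(\pi')$ and regular after inverting $p$.
	It is therefore normal.
	The last conclusion is equivalent to $C / \pi C$ being a discrete valuation ring.
	Thus we may enlarge $R$ and assume that $z = 0$.

	The prime $Z B$ is totally ramified in $C$.
	Choose a $B$-embedding of $C$ in $\Kbar[[Z^{1 / p}]]$.
	The order of vanishing filters the free $R$-module $C / Z C$
	by saturated submodules with successive quotients of rank one.
	Lifting an adapted basis, we obtain a $B$-basis $w_{0}, \dots, w_{p - 1}$ of $C$ with
		\[
			w_{j} = \kappa_{j} Z^{j / p} + (\text{higher terms}),
			\qquad \kappa_{j} \in \Kbar^{\times}.
		\]
	The conjugates of $w_{j}$ are obtained by $Z^{1 / p} \mapsto \zeta_{p}^{i} Z^{1 / p}$.
	The norm of $w_{j}$ lies in $B$ and begins with $\pm \kappa_{j}^{p} Z^{j}$,
	so $v(\kappa_{j}) \ge 0$.
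	Since $\det(\zeta_{p}^{i j})^{2} = \pm p^{p}$, the discriminant of this basis begins with
	$\pm p^{p} (\prod_{j} \kappa_{j}^{2}) Z^{p - 1}$.
	On the other hand, the ramified primes of height one are the factors of $S$,
	and they are totally and tamely ramified.
	So the discriminant is $S^{p - 1}$ times a unit, and
		\[
			(p - 1) \, v(S'(0)) = p + 2 \sum_{j} v(\kappa_{j}) \ge p.
		\]
	This is the required inequality.

	If equality holds, then $\kappa_{1}$ is a unit.
	Put $w = w_{1}$.
	The discriminant of $1, w, \dots, w^{p - 1}$ begins with a unit times $p^{p} Z^{p - 1}$,
	as does that of the $w_{j}$.
	Hence these powers form a basis of $C$.
	The minimal polynomial of $w$ is congruent to $X^{p}$ modulo $Z$,
	and its constant term is $Z$ times a unit.
	Its reduction modulo $\pi$ is thus an Eisenstein polynomial,
	and $C / \pi C$ is a discrete valuation ring.
\end{proof}


\subsection{Reduction to one step of degree $p$}
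\label{Sect:Reduction}

The following will be proved in Section \ref{Sect:Proof}.

\begin{prop}
	\label{Prop:Step}
	Let $L / k((t))$ be cyclic of degree $p^{n}$ with $n \ge 2$,
	and let $M$ be its subextension of degree $p^{n - 1}$.
	Let $R_{0} \subset R$ be coefficient rings
	with $\zeta_{p^{n - 1}} \in R_{0}$ and $\zeta_{p^{n}} \in R$,
	such that every element of $R_{0}$ is a $p$-th power in $R / p R$.
	Let $B_{0}$ be a lift of $M$ over $R_{0}$ having a branch point of degree prime to $p$.
	Then $B_{0}$ extends to $L$ over $R$.
\end{prop}

Since $R_{0} / p R_{0}$ is generated by $\pi_{0}$ over the perfect field $k$,
the condition on $p$-th powers holds for $R = R_{0}[\pi_{0}^{1 / p}]$.
It also holds for $W[\zeta_{p^{n - 1}}] \subset W[\zeta_{p^{n}}]$.

We deduce Theorem \ref{Thm:Main}.
Suppose first that $N$ is a power of $p$ and $M \ne k((t))$.
A branch point of $B$ is a branch point of every lift extending $B$,
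and it stays totally ramified if it was so.
If its degree is prime to $p$, this degree is unchanged over $R[\pi^{1 / p^{i}}]$.
Applying the proposition $s$ times gives
Assertions \ref{Ass:Main:Point} and \ref{Ass:Main:PrimeToP} in this case.
For the last sentence of Assertion \ref{Ass:Main:PrimeToP},
note that a Galois-stable set of $m + 1$ points
has an orbit of size prime to $p$ when $p \nmid m + 1$.

If $N > 1$ is a power of $p$ and $M = k((t))$, we start with the lift of \cite{SOS89}.
After multiplying $T$ by a unit,
the subextension of degree $p$ of $L$ is given by $X^{p} - X = t^{- m_{1}}$ with $p \nmid m_{1}$.
Proposition \ref{Prop:Smooth} applies to $\Phi = T^{p m_{1}} (1 + \lambda^{p} T^{- m_{1}})$,
for which $S = T (T^{m_{1}} + \lambda^{p})$.
It gives a lift of this subextension, branched at $T = 0$, over any $R$ containing $\zeta_{p}$.
We then continue as above.

For Assertion \ref{Ass:Main:Point} in general, put the given point at $T = 0$.
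Write $L = L_{1}(t^{1 / d})$ and $M = M_{1}(t^{1 / d'})$,
where $p \nmid d$ and $L_{1} \supset M_{1}$ have $p$-power degree.
In any lift of degree $e$ that is totally ramified at $T = 0$, the point above $0$ is rational,
so $T$ is a unit times the $e$-th power of a coordinate.
Every unit of a power series ring over a coefficient ring is a $d$-th power.
Hence the lift of $k((t^{1 / d'}))$ inside $B$ is $A[T^{1 / d'}]$.
By the previous cases, the lift of $M_{1}$ inside $B$ extends over $R' = R[\pi^{1 / p^{s}}]$
to a lift $R'[[Z_{1}]]$ of $L_{1}$
in which $T$ is a unit times $Z_{1}^{[L_{1} : k((t))]}$.
Adjoining $T^{1 / d}$ and normalizing yields $R'[[Z_{1}^{1 / d}]]$.
This is a lift of $L$ extending $B$.

Finally, $B$ always has a totally ramified point of degree at most $m + 1$.
If $d' = 1$, this follows from Proposition \ref{Prop:Branch}, or is trivial when $M = k((t))$.
If $d' > 1$, let $\rho$ be an element of order $d'$ of the Galois group.
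Then $\rho(Z) - Z$ has order one modulo $\pi$, so $\rho$ has exactly one fixed point.
This point is rational and is fixed by the whole group.
Thus Assertion \ref{Ass:Main:Bound} follows from Assertion \ref{Ass:Main:Point}.


\section{Proof of Theorem \ref{Thm:Main}}
\label{Sect:Proof}

It remains to prove Proposition \ref{Prop:Step}.


\subsection{Modules of approximate solutions}

In this subsection, $A = R[[T]]$ is any power series ring with $\zeta_{p} \in R$,
and $F$ is any unit of $\E = \E_{A}$.

\begin{defi}
	We put
		\[
			\Lambda_{A}(F) = \{ h \in \E \mid F h^{p} \in A + \lambda^{p} \E \},
		\]
	and write $\Lambda_{l} = \Lambda_{A}(T^{- l} F)$ for $l \in \Z$.
\end{defi}

\begin{prop} \mbox{}
	\label{Prop:Module}
	\begin{enumerate}
		\item \label{Ass:Module:Root}
			If $u \in \E$ and $u^{p} \in T^{l} A + \lambda^{p} \E$,
			then $u \in T^{\lceil l / p \rceil} A + \lambda \E$.
		\item \label{Ass:Module:Product}
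			If $h_{i} \in \Lambda_{l_{i}}$ for $1 \le i \le p$ and $l = \sum_{i} l_{i}$,
			then $p F h_{1} \cdots h_{p} \in p T^{\lceil l / p \rceil} A + \lambda^{p} \E$.
		\item \label{Ass:Module:Module}
			Each $\Lambda_{l}$ is an $A$-submodule of $\E$ containing $\lambda \E$.
			We have $\Lambda_{l + 1} \subset \Lambda_{l}$ and $\Lambda_{l + p} = T \Lambda_{l}$.
		\item \label{Ass:Module:Length}
			The $R$-modules $\Lambda_{0} / \Lambda_{p}$ and $R / \lambda R$ have the same length.
	\end{enumerate}
\end{prop}

\begin{proof}
	\ref{Ass:Module:Root}.
	Write $u = u_{1} + u_{2}$, where $u_{2}$ collects the terms of degree less than $l / p$.
	The terms of degree less than $l$ of $u^{p} - u_{1}^{p}$ are divisible by $\lambda^{p}$.
	Suppose that $v(u_{2}) < v(\lambda)$, and write $u_{2} = \pi^{j} u_{3}$ with $u_{3}$ a unit.
	Then $v(p u_{2}) > v(u_{2}^{p})$,
	so $(u^{p} - u_{1}^{p}) / \pi^{p j}$ reduces to $\bar{u}_{3}^{p}$.
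	This has order less than $l$, a contradiction.

	\ref{Ass:Module:Product}.
	Apply Assertion \ref{Ass:Module:Root} to $u = F h_{1} \cdots h_{p}$,
	for which $u^{p} = \prod_{i} F h_{i}^{p}$, and multiply by $p$.

	\ref{Ass:Module:Module}.
	Closure under addition follows from Assertion \ref{Ass:Module:Product} and the binomial theorem.
	The rest is clear from the definition.

	\ref{Ass:Module:Length}.
	For large $j$, both $F$ and $F^{-1}$ lie in $T^{- p j} A + \lambda^{p} \E$.
	Put $\Lambda' = T^{j} A + \lambda \E$.
	Then $\Lambda' \subset \Lambda_{0} \subset T^{- 2 j} \Lambda'$ by Assertion \ref{Ass:Module:Root}.
	So $\Lambda_{0} / \Lambda' \cong T \Lambda_{0} / T \Lambda'$ has finite length.
	It follows that $\Lambda_{0} / T \Lambda_{0}$ has the same length as
	$\Lambda' / T \Lambda' \cong R / \lambda R$.
\end{proof}

\begin{defi}
	We call $F$ \emph{stable} if
	$\Lambda_{A \otimes_{R} R'}(F) = \Lambda_{A}(F) \otimes_{R} R'$
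	for every coefficient ring $R' \supset R$.
\end{defi}


\subsection{Stability of the Kummer class}
\label{Sect:Stable}

For the rest of Section \ref{Sect:Proof}, we keep the assumptions of Proposition \ref{Prop:Step}.
Let $A_{0} = R_{0}[[T]]$ be the ring of invariants of $B_{0}$,
and let $A$, $B$ be obtained from $A_{0}$, $B_{0}$ by extension to $R$.
Let $\Delta \in B_{0}$ be as in Proposition \ref{Prop:Branch}.
Let $\sigma$ generate $\Gal(L / k((t)))$ and put $\zeta = \zeta_{p^{n}}$.

We call $y \in B_{0}$ \emph{admissible} if $\sigma y = \zeta^{p} y$,
if $y$ is non-zero modulo $\pi_{0}$, and if all its zeros are ramification points.
Such an element exists.
Indeed, Kummer theory gives $0 \ne y \in \Frac B_{0}$ with $\sigma y = \zeta^{p} y$.
As $A_{0}$ is factorial, we may assume that $y^{p^{n - 1}}$ lies in $A_{0}$
and has no prime factor of multiplicity $\ge p^{n - 1}$.
Then $y \in B_{0}$, and each of these prime factors ramifies in $B_{0}$, whereas $\pi_{0}$ does not.
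An element of order $p$ of $\Gal(M / k((t)))$ multiplies an admissible $y$
by a primitive $p$-th root of unity.
Hence the order of $y$ at every ramification point is prime to $p$.
The product of $y$ with a monic polynomial in $R_{0}[T]$
whose roots are branch points is again admissible.

Let $\cF$ be the unramified extension of $\E_{B}$ with residue field $L$.
It is Galois over $\E_{A}$ with group $\langle \sigma \rangle$.
By Kummer theory, after dividing by a power of $\pi$,
we find $\varepsilon \in \cF^{\times}$ with $\sigma \varepsilon = \zeta \varepsilon$.
For an admissible $y$, we put
	\[
		F = \varepsilon^{p} / y \in \E_{A}^{\times}.
	\]

\begin{prop}
	\label{Prop:Stable}
	The unit $F$ is stable.
\end{prop}

This is the only place where the condition on $p$-th powers enters.
That condition gives information modulo $p$ only.
The next lemma lets us pass from $p$ to $\lambda^{p}$.

\begin{lemm}
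	\label{Lem:Key}
	If $H \in B$ and $H^{p} \in \Delta B + \lambda^{p} B$, then $H \in \Delta B + \mu B$.
\end{lemm}

\begin{proof}
	By faithful flatness we may enlarge $R$ so that it contains the zeros $z_{i}$ of $\Delta$.
	Put $\Delta_{i} = \Delta / (Z - z_{i})$ and $\lambda_{i} = \Delta'(z_{i}) = \Delta_{i}(z_{i})$.
	By Proposition \ref{Prop:Branch} and \eqref{Eq:Lambda},
	we have $v(\lambda_{i}) = v(\lambda)$ and $\lambda_{i}^{p - 1} \equiv - p \pmod{\lambda^{p}}$.
	The assumption gives $H(z_{i}) = c_{i} \lambda_{i}$ with $c_{i} \in R$.
	Comparing values at the $z_{i}$, we find
		\[
			H \equiv \sum_{i} c_{i} \Delta_{i},
			\qquad
			H^{p} \equiv \sum_{i} c_{i}^{p} \lambda_{i}^{p - 1} \Delta_{i}
			\pmod{\Delta B}.
		\]
	Hence $p \sum_{i} c_{i}^{p} \Delta_{i} \in \Delta B + \lambda^{p} B$.
	Divide by the unit $\Delta$ of $\E_{B}$
	and expand $1 / (Z - z_{i}) = \sum_{j \ge 0} z_{i}^{j} Z^{- j - 1}$.
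	The coefficients of the negative powers of $Z$ give
		\[
			\sum_{i} c_{i}^{p} z_{i}^{j} \equiv 0 \pmod{\lambda}
			\qquad (j \ge 0).
		\]
	Since $\lambda$ divides $p$, we obtain
	$(\sum_{i} c_{i} z_{i}^{j})^{p} \equiv \sum_{i} c_{i}^{p} z_{i}^{p j} \equiv 0 \pmod{\lambda}$.
	So $\mu$ divides $\sum_{i} c_{i} z_{i}^{j}$ for every $j \ge 0$.
	This says that $\sum_{i} c_{i} / (Z - z_{i}) \in \mu \E_{B}$.
	Therefore $\sum_{i} c_{i} \Delta_{i} \in B \cap \mu \E_{B} = \mu B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Stable}]
	The orders of $y$ at the zeros of $\Delta$ are prime to $p$.
	So we can write $y = y_{1} y_{2}^{p}$ in $B_{0}$,
	where $\Delta$ divides $y_{1}$ and $y_{1}$ divides $\Delta^{p}$.
	Modulo $\lambda$, the element $\varepsilon$ is invariant under $\Gal(L / M)$.
	Thus $\varepsilon \equiv \varepsilon_{0} \pmod{\lambda}$ for some $\varepsilon_{0} \in \E_{B}$,
	and $F \equiv \varepsilon_{0}^{p} / y \pmod{\lambda^{p}}$.
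	By \eqref{Eq:Intersect}, $\Lambda_{A}(F)$ is the kernel of the $R$-linear map
		\[
			\E_{A} \to \E_{B} / \Lambda_{B}(1 / y_{1}),
			\qquad
			h \mapsto \varepsilon_{0} h / y_{2}.
		\]
	The same description holds over any $R' \supset R$.
	Since $R'$ is flat over $R$, it suffices to show that $1 / y_{1} \in \E_{B}^{\times}$ is stable.

	Put $J = \{ H \in \E_{B} \mid H^{p} / y_{1} \in B + p \E_{B} \}$.
	An element $H$ of $\E_{B}$ lies in $J$ if and only if $\mu H \in \Lambda_{B}(1 / y_{1})$.
	We claim that
		\begin{equation} \label{Eq:Decomp}
			\Lambda_{B}(1 / y_{1}) = \Delta B + \mu J.
		\end{equation}
	The left-hand side is a module containing $\Delta$ and $\mu J$.
	Conversely, let $H \in \Lambda_{B}(1 / y_{1})$.
	By Assertion \ref{Ass:Module:Root} of Proposition \ref{Prop:Module},
	we have $H \in B + \lambda \E_{B}$.
	As $\lambda \E_{B} \subset \mu J$, we may assume that $H \in B$.
	Then $H^{p} \in y_{1} B + \lambda^{p} B$,
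	and Lemma \ref{Lem:Key} gives $H = \Delta H_{1} + \mu H_{2}$ with $H_{1}, H_{2} \in B$.
	Now $\mu H_{2} = H - \Delta H_{1}$ lies in $\Lambda_{B}(1 / y_{1})$, so $H_{2} \in J$.
	This proves \eqref{Eq:Decomp}, over $R$ and equally over any $R'$.

	It remains to see that the formation of $J$ commutes with extension of $R$.
	The coefficients of $1 / y_{1}$ lie in $R_{0}$, so they are $p$-th powers in $R / p R$.
	Hence $1 / y_{1} \equiv \sum_{j = 0}^{p - 1} Z^{j} u_{j}^{p} \pmod{p}$ with $u_{j} \in \E_{B}$, and
		\[
			H^{p} / y_{1} \equiv \sum_{j = 0}^{p - 1} Z^{j} (u_{j} H)^{p} \pmod{p}.
		\]
	Modulo $p$, the $j$-th summand involves only exponents congruent to $j$ modulo $p$.
	Since $v(\lambda / \mu) = 1 / p$, we conclude that $H \in J$ if and only if
	$u_{j} H \in B + (\lambda / \mu) \E_{B}$ for all $j$.
	Thus $J$ is the kernel of an $R$-linear map,
	and its analog over $R'$ is the kernel of the base change of that map.
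\end{proof}


\subsection{The case of a rational branch point}
\label{Sect:Rational}

We first state the condition that a solution must satisfy.
This lemma does not require the branch point to be rational.

\begin{lemm}
	\label{Lem:Leading}
	Let $G \in A$ and $h \in \E_{A}^{\times}$ satisfy $G \equiv F h^{p} \pmod{\lambda^{p}}$.
	Let $x$ be a branch point of $B$,
	and let $c$ be the first non-zero Taylor coefficient of $G$ at $x$.
	\begin{enumerate}
		\item \label{Ass:Leading:Ineq}
			We have $v(c) \ge 1$.
		\item \label{Ass:Leading:Lift}
			Assume that $v(c) = 1$ and $v(G - F h^{p}) > v(\lambda^{p})$.
			Then $B$ extends to $L$ over $R$.
			Moreover, $G$ has exactly $m_{n} - m_{n - 1}$ zeros other than $x$, counted with multiplicity,
			where the $m_{i}$ are the upper breaks of $L$.
	\end{enumerate}
\end{lemm}

\begin{proof}
	\ref{Ass:Leading:Ineq}.
	Put $\Phi = y G$.
	Then $\Phi = (\varepsilon h)^{p} (1 + \lambda^{p} u)$ with $u \in \E_{A}$,
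	so $\Phi$ is a $p$-th power in an unramified extension of $\E_{B}$.
	At a ramification point, the order of $G$ as an element of $B$ is divisible by $p$,
	so that of $\Phi$ is prime to $p$.
	Thus Proposition \ref{Prop:Smooth} applies to $\Phi$ and a point $z$ above $x$.
	Let $S$ and $C$ be as there.
	Over $R(x)$, write $G = (T - x)^{l} G_{1}$ with $G_{1}(x) = c$.
	Then $S$ divides $\Delta G_{1}$, and therefore
		\[
			v(\lambda^{p}) \le v(S'(z)) \le v(\Delta'(z)) + v(c) = v(\lambda) + v(c).
		\]

	\ref{Ass:Leading:Lift}.
	Both inequalities are now equalities.
	So $C$ is a power series ring and $\Delta G_{1} / S$ is a unit.
	Since $v(u) > 0$, the element $1 + \lambda^{p} u$ is a $p$-th power in $\E_{A}$.
	Hence $\Phi = \eta^{p}$ for some $\eta \in \cF$ with $\sigma \eta = \zeta \eta$.
	This realizes $C$ as a $\sigma$-stable subring of $\cF$.
	The equivariant map $C / \pi C \to L$ is injective,
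	because its source is a domain finite over $\Order_{M}$.
	Its image is a discrete valuation ring of rank $p$ over $\Order_{M}$, hence is $\Order_{L}$.
	Thus $C$ is a lift of $L$ extending $B$.
	Finally, since $\Delta G_{1} / S$ is a unit, the zeros of $G_{1}$ are simple
	and are exactly the branch points of $C$ over $A$ that are not branch points of $B$.
	Proposition \ref{Prop:Branch} gives their number.
\end{proof}

In the rest of this subsection, we assume that $T = 0$ is a branch point of $B_{0}$.
In view of the lemma, the following proves Proposition \ref{Prop:Step} in this case.

\begin{prop}
	\label{Prop:Solve}
	There are an integer $0 \le l < p$, a unit $h \in \E_{A}^{\times}$ and $G \in T^{l} A$
	such that $v(G - F h^{p}) > v(\lambda^{p})$
	and the coefficient of $T^{l}$ in $G$ has valuation $1$.
\end{prop}

Let $c_{l}(h) \in R$ be the coefficient of $T^{l}$ in $F h^{p}$.
An element $h$ of $\Lambda_{l}$ lies in $\Lambda_{l + 1}$ if and only if $\lambda^{p}$ divides $c_{l}(h)$.
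If $h \in \E_{A}$ is not a unit, then $h + T^{j}$ is one, and
	\begin{equation} \label{Eq:Perturb}
		F (h + T^{j})^{p} - F h^{p} \in T^{l + 1} A + \lambda^{p} \pi \E_{A}
		\qquad \text{for large $j$}.
	\end{equation}
After this modification if necessary,
apply Assertion \ref{Ass:Leading:Ineq} of Lemma \ref{Lem:Leading}
to the part of degree $\ge l$ of $F h^{p}$.
We obtain
	\begin{equation} \label{Eq:Lower}
		v(c_{l}(h)) \ge 1
		\qquad \text{for all $l \ge 0$ and $h \in \Lambda_{l}$}.
	\end{equation}
A count of lengths shows that equality occurs.

\begin{lemm}
	\label{Lem:Cyclic}
	For $0 \le l < p$, the $R$-module $\Lambda_{l} / \Lambda_{l + 1}$ is isomorphic to $R / \mu R$.
	If $h \in \Lambda_{l}$ generates it, then $v(c_{l}(h)) = 1$.
\end{lemm}

\begin{proof}
	We first show that
		\begin{equation} \label{Eq:Gap}
			h \in \Lambda_{l}, \quad v(c_{l}(h)) > p \, v(\lambda / \pi)
			\quad \Longrightarrow \quad
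			h \in \Lambda_{l + 1}.
		\end{equation}
	For such $h$, there is an element $a$ of some $R' \supset R$
	with $v(a) < v(\pi)$ and $v(a^{p} c_{l}(h)) \ge v(\lambda^{p})$.
	Since $y T^{l + 1}$ is admissible, $T^{- l - 1} F$ is stable by Proposition \ref{Prop:Stable}.
	Hence $a h \in \Lambda_{l + 1} \otimes_{R} R'$.
	By flatness, $a \in I R'$, where $I \subset R$ is the annihilator of $h$ modulo $\Lambda_{l + 1}$.
	This forces $I = R$ and proves \eqref{Eq:Gap}.

	Next let $h, h' \in \Lambda_{l}$ have classes killed by $\pi$.
	The function $(a, b) \mapsto (\pi / \lambda)^{p} c_{l}(a h + b h')$
	is a binary form of degree $p$ that takes values in $R$ on $R^{2}$.
	As $k$ is infinite, its coefficients lie in $R$.
	As $k$ is algebraically closed, its reduction has a non-trivial zero.
	By \eqref{Eq:Gap}, the classes of $h$ and $h'$ are linearly dependent over $k$.
	Therefore the module $\Lambda_{l} / \Lambda_{l + 1}$, which has finite length, is cyclic.

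	By \eqref{Eq:Lower}, it is killed by $\mu$.
	By Assertion \ref{Ass:Module:Length} of Proposition \ref{Prop:Module},
	the sum of the lengths of these $p$ modules is $p$ times the length of $R / \mu R$.
	So each of them is isomorphic to $R / \mu R$.
	If $h$ is a generator, then $(\mu / \pi) h \notin \Lambda_{l + 1}$.
	Now \eqref{Eq:Gap} gives $v(c_{l}(h)) \le p \, v(\lambda / \mu) = 1$,
	and \eqref{Eq:Lower} gives equality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Solve}]
	Choose $h_{j} \in \Lambda_{j}$ generating $\Lambda_{j} / \Lambda_{j + 1}$ for $0 \le j < p$.
	By the definition of $\Lambda_{j}$ and Assertion \ref{Ass:Module:Product} of Proposition \ref{Prop:Module},
	we can write
		\[
				F \cdot \Bigl( \sum_{j} X_{j} h_{j} \Bigr)^{p}
			=
				\sum_{\nu} (G_{\nu} + \lambda^{p} \theta_{\nu}) X^{\nu}.
		\]
	Here $\nu = (\nu_{0}, \dots, \nu_{p - 1})$ runs through the multi-indices of total degree $p$,
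	$\theta_{\nu} \in \E_{A}$,
	and $G_{\nu} \in A$ vanishes at $T = 0$ to order at least $\sum_{j} j \nu_{j} / p$.
	Consider
		\[
				\Theta(X_{0}, \dots, X_{p - 1}, Y)
			=
					\sum_{\nu} \bar{\theta}_{\nu} X^{\nu}
				+
					\bar{F} \cdot \Bigl(
						Y^{p} - \Bigl( \sum_{j} X_{j} \bar{h}_{j} \Bigr)^{p - 1} Y
					\Bigr).
		\]
	For $a_{j} \in A$ and $b \in \E_{A}$, put
	$h = \sum_{j} a_{j} h_{j} + \lambda b$ and $G = \sum_{\nu} G_{\nu} a^{\nu}$.
	By \eqref{Eq:Lambda}, the element $(F h^{p} - G) / \lambda^{p}$ lies in $\E_{A}$
	and reduces to $\Theta(\bar{a}_{0}, \dots, \bar{a}_{p - 1}, \bar{b})$.

	Lang proved that a form over $k((t))$ whose number of variables exceeds its degree
	has a non-trivial zero (\cite{Lan52}).
	The form $\Theta$ has degree $p$ and $p + 1$ variables.
	Let $(\bar{a}_{0}, \dots, \bar{a}_{p - 1}, \bar{b})$ be a non-trivial zero.
	The $\bar{a}_{j}$ are not all zero, since $\bar{F} \ne 0$.
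	After scaling, they lie in $k[[t]]$ and one of them is a unit.
	Let $l$ be the least index for which $\bar{a}_{l}$ is a unit.
	Choose lifts $b \in \E_{A}$ and $a_{j} \in A$, with $a_{j} \in T A$ for $j < l$.
	The resulting $h$ and $G$ satisfy $v(G - F h^{p}) > v(\lambda^{p})$.

	Each $G_{\nu} a^{\nu}$ vanishes at $T = 0$ to order at least
		\[
			\frac{1}{p} \Bigl( \sum_{j < l} (j + p) \nu_{j} + \sum_{j \ge l} j \nu_{j} \Bigr) \ge l,
		\]
	so $G \in T^{l} A$.
	Since $T \Lambda_{j} = \Lambda_{j + p}$, we have $h \equiv a_{l}(0) h_{l}$ modulo $\Lambda_{l + 1}$.
	Thus $h$ generates $\Lambda_{l} / \Lambda_{l + 1}$,
	and $v(c_{l}(h)) = 1$ by Lemma \ref{Lem:Cyclic}.
	The coefficient of $T^{l}$ in $G$ is congruent to $c_{l}(h)$ modulo $\lambda^{p}$,
	so it has valuation $1$.
	If $h$ is not a unit, we modify $h$ and $G$ using \eqref{Eq:Perturb}.
\end{proof}


\subsection{The case of a branch point of degree prime to $p$}

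Let $x$ be a branch point of $B_{0}$ of degree $d$ prime to $p$,
with minimal polynomial $\Pi \in R_{0}[T]$.
Choose $R' \supset R(x)$ so that every element of $R_{0}(x)$ is a $p$-th power in $R' / p R'$,
and put $A' = A \otimes_{R} R'$.
We solve the problem over $R'$ and then descend to $R$.

Let $j \ge 0$.
Apply Proposition \ref{Prop:Solve} to the rings $R_{0}(x) \subset R'$,
the coordinate $T - x$ and the admissible element $y \Pi^{j}$.
Let $l$, $h$, $G$ be the result.
By Lemma \ref{Lem:Leading}, $G$ has $l + m_{n} - m_{n - 1}$ zeros.
Since $\bar{G} = \bar{F} t^{- j d} \bar{h}^{p}$, we have
	\[
		l + m_{n} - m_{n - 1} \equiv \ord_{t} \bar{F} - j d \pmod{p}.
	\]
As $p \nmid d$, we can choose $j$ so that this forces $l = 0$.
Replace $y$ by $y \Pi^{j}$, and $F$ accordingly.
We then have $G \in A'$ and $h \in \E_{A'}^{\times}$ with
	\[
		G \equiv F h^{p} \pmod{\lambda^{p} \pi'},
		\qquad
		v(G(x)) = 1.
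	\]

The unit $F$ is stable over $R$ by Proposition \ref{Prop:Stable}, and $R' = R + \pi' R'$.
So there is $h_{2} \in \Lambda_{A'}(F)$ such that the unit $h_{1} = h + \pi' h_{2}$ lies in $\Lambda_{A}(F)$.
By \eqref{Eq:Lower} over $R'$ in the coordinate $T - x$,
we have $F h_{2}^{p} \equiv G_{2} \pmod{\lambda^{p}}$ for some $G_{2} \in A'$ with $v(G_{2}(x)) \ge 1$.
Assertion \ref{Ass:Module:Product} of Proposition \ref{Prop:Module} now gives $G_{3} \in A'$ with
	\[
		F h_{1}^{p} \equiv G + \pi'^{p} G_{2} + p \pi' G_{3} \pmod{\lambda^{p} \pi'}.
	\]
Let $G_{1} \in A$ be the part of $F h_{1}^{p} \in \E_{A}$ of non-negative degree in $T$.
It is congruent to both sides modulo $\lambda^{p} \pi'$.
Hence $v(G_{1} - F h_{1}^{p}) > v(\lambda^{p})$ and $v(G_{1}(x)) = 1$.
By Lemma \ref{Lem:Leading}, $B$ extends to $L$ over $R$.

This finishes the proof of Proposition \ref{Prop:Step}, and with it that of Theorem \ref{Thm:Main}.


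\section{Proof of Theorem \ref{Thm:Sharp}}
\label{Sect:Sharp}

Both examples in this section are of the Kummer--Artin--Schreier type of \cite{SOS89}.
Let $P \in R[T]$ be monic of degree $a \ge 1$ with $P \equiv T^{a} \pmod{\pi}$, and let $\beta \in \pi R$.
Consider the cover
	\begin{equation} \label{Eq:Example}
		y^{p} = f, \qquad f = P^{p} + \lambda^{p} (T + \beta).
	\end{equation}
The substitution $y = P + \lambda Z$ gives a monic equation for $Z$ over $A$.
Its reduction is the Eisenstein equation $Z^{p} - t^{(p - 1) a} Z = t$.
Hence $B = A[Z]$, with the action $Z \mapsto \zeta_{p} Z + P$, is a lift of the extension
	\[
		M \colon \quad X^{p} - X = t^{- m}, \qquad m = p a - 1.
	\]
Its $m + 1$ branch points are the roots of $f$.
Let $L_{m} \supset M$ be the cyclic extension of degree $p^{2}$ given by the Witt vector $(t^{- m}, 0)$.
Its upper breaks are $m$ and $p m$ (\cite[\S 2]{OW14}).
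We put
	\[
		b = (p - 1) m, \qquad r = v(\lambda) / m = 1 / b.
	\]
By Proposition \ref{Prop:Branch}, a lift of $L_{m}$ extending $B$
has $b$ branch points besides the roots of $f$.
We call them \emph{new}.
They have index $p$, while the roots of $f$ have index $p^{2}$.

\begin{lemm}
	\label{Lem:Radius}
	Let $x_{0}$ be a root of $f$, and assume that $v(x - x_{0}) > r$ for every root $x$ of $f$.
	In any lift of $L_{m}$ extending $B$,
	every new branch point $\gamma$ satisfies $v(\gamma - x_{0}) = r$.
\end{lemm}

\begin{proof}
	Apply Assertion \ref{Ass:Branch:Distance} of Proposition \ref{Prop:Branch} at $x_{0}$
	to both lifts and subtract.
	This gives $\sum_{\gamma} v(\gamma - x_{0}) = 1 = b r$.
	It therefore suffices to show that the largest term $\rho = v(\gamma - x_{0})$ is at most $r$.
	Suppose that $\rho > r$.
	Then $v(\gamma - x) > r$ for each of the $m$ roots $x \ne x_{0}$ of $f$.
	For the other new points $\gamma'$, we have $v(\gamma - \gamma') \ge v(\gamma' - x_{0})$.
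	The distance formula at $\gamma$ now gives
		\[
			1 + v(\lambda) > \rho + m r + (1 - \rho) = 1 + v(\lambda),
		\]
	which is absurd.
\end{proof}


\subsection{Proof of the part ``the degree is unbounded''}

Let $R$ and $q$ be as in Assertion \ref{Ass:Sharp:Unbounded} of Theorem \ref{Thm:Sharp}.
Take $P = T^{q} - \pi$ and $\beta = 0$, so that $m = p q - 1$.
Since $v(\pi) \le v(\lambda) / p$ and $q < m < p q$, we have
	\[
		v(\pi) / q < r < v(\lambda) / q.
	\]
A root $x$ of $f$ satisfies $v(P(x)) > v(\lambda) > v(\pi)$, so $v(x) = v(\pi) / q$.
For two roots $x$ and $x_{0}$, we have $(x - x_{0})^{q} \equiv P(x) - P(x_{0}) \pmod{p}$.
Hence $v(x - x_{0}) \ge v(\lambda) / q > r$, and Lemma \ref{Lem:Radius} applies.

Suppose that $B$ extends to $L_{m}$ over $R'$.
Each new branch point $\gamma$ satisfies $v(\gamma - x_{0}) = r > v(x_{0})$,
so $v(\gamma) = v(\pi) / q$.
The product of the new branch points lies in $R'$ and has valuation $b \, v(\pi) / q$.
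Since $b$ is prime to $p$, it follows that $q$ divides $v(\pi) / v(\pi') = [R' : R]$.


\subsection{Proof of the part ``the bound is attained''}

Let $R = W[\zeta_{p^{4}}]$, so that $v(\lambda) = p^{3} v(\pi)$.
Take $a = p^{2} + p + 1$, $P = T^{a}$ and $\beta = \pi$.
Thus
	\[
		f = T^{p a} + \lambda^{p} (T + \pi).
	\]
Put $\delta = (p^{4} + 1) v(\pi) / (p a)$.
Since $p^{3} < m$ and $p a < p^{4} + 1 < p^{3} a$, we have
	\begin{equation} \label{Eq:Order}
		r < v(\pi) < \delta < v(\mu).
	\end{equation}
The Newton polygon shows that every root of $f$ has valuation $\delta$.
In particular, Lemma \ref{Lem:Radius} applies.
We have $p^{4} + 1 \equiv p + 1 \pmod{a}$, so $p^{4} + 1$ is prime to $p a$.
Hence $[R(x_{0}) : R] = p a = m + 1$ for every root $x_{0}$.

Let $L = L_{m}(t^{1 / d})$, and suppose that $B$ extends to $L$ over $R'$.
As we saw at the end of Section \ref{Sect:Reduction},
a lift of $L$ has a rational totally ramified point because $d > 1$.
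So $R'$ contains a root $x_{0}$ of $f$.
Assertion \ref{Ass:Sharp:Attained} of Theorem \ref{Thm:Sharp} is therefore a consequence of the following.

\begin{prop}
	\label{Prop:Root}
	If $B$ extends to $L_{m}$ over $R' \supset R(x_{0})$, then $p$ divides $[R' : R(x_{0})]$.
\end{prop}

\begin{proof}
	Suppose not.
	Then the integer $\delta / v(\pi')$ is prime to $p$, while $v(\pi) / v(\pi')$ is divisible by $p$.
	We obtain a contradiction by differentiating the Kummer equation with respect to $\pi'$.

	Put $U = T - x_{0}$, $A' = R'[[U]]$ and $\E = \E_{A'}$.
	Let $C$ be the lift of $L_{m}$ and put $\cF = \E_{C}$.
	On $\E$ define
		\[
			v_{r} \Bigl( \sum_{i} a_{i} U^{i} \Bigr) = \inf_{i} \, (v(a_{i}) + i r).
		\]
	The elements with $v_{r} \ge 0$ form a subring $\E^{+}$ containing $A'$.
	The different of $R'$ over $W$ is divisible by that of $W[\zeta_{p^{4}}]$, hence by $p^{3}$.
	So there is a $W$-derivation $D$ of $R' / p^{3} R'$ with $D \pi' = \pi'$.
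	We extend it coefficientwise to $\E / p^{3} \E$, so that $D U = 0$,
	and then uniquely to the \'etale extension $\cF / p^{3} \cF$.
	It preserves all ideals and does not decrease $v_{r}$.
	(Estimates for residue classes refer to suitable representatives.)
	Since $D$ sends units of $R' / p^{3} R'$ to non-units and $p \nmid \delta / v(\pi')$,
	we have $v(D x_{0}) = \delta$.

	Let $\sigma$ be a generator of the Galois group with $\sigma y = \zeta_{p} y$.
	Choose $0 \ne \eta \in \Frac C$ with $\sigma \eta = \zeta_{p^{2}} \eta$.
	Then $\eta^{p} = y g$ with $g \in \Frac A'$.
	We may assume that $g$ lies in $A'$ and has no prime factor of multiplicity $\ge p$.
	Then $\eta \in \cF^{\times}$, and the zeros of $g$ are branch points of $C$.
	Thus
		\[
			g = u U^{j} G_{1} G_{2},
			\qquad u \in A'^{\times}, \quad G_{1}, G_{2} \in R'[U^{-1}],
		\]
	where $G_{1}$ (resp.\ $G_{2}$) is a product of factors $1 - (x - x_{0}) U^{-1}$
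	with $x$ a root of $f$ (resp.\ a new branch point).
	Let $G_{0} \in R'[U^{-1}]$ be the product of these factors over all new branch points, each taken once.
	By Lemma \ref{Lem:Radius}, $G_{0}$, $G_{1}$ and $G_{2}$ are units of $\E^{+}$,
	and the coefficient of $U^{- b}$ in $G_{0}$ has valuation $1$.
	We have
		\begin{equation} \label{Eq:Derivative}
				p \frac{D \eta}{\eta}
			=
				\frac{D y}{y} + \frac{D G_{1}}{G_{1}} + \frac{D G_{2}}{G_{2}} + \frac{D u}{u}.
		\end{equation}
	We will see that both sides lie in $\E$ modulo $p \mu$.
	We multiply them by $G_{0}$ and compare the coefficients of $U^{- b - 1}$ modulo $p \mu$.

	Consider the left-hand side.
	Since $\eta$ is invariant modulo $\mu$, it is congruent modulo $\mu$ to some $H \in \E^{\times}$.
	Since $y \equiv T^{a} \pmod{\lambda}$, we have
		\[
			H^{p} \equiv U^{a + j} \cdot (1 + x_{0} U^{-1})^{a} u G_{1} G_{2} \pmod{\lambda}.
		\]
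	Hence $p$ divides $a + j$,
	and $H_{1} = U^{- (a + j) / p} H$ satisfies $H_{1}^{\pm p} \in \E^{+} + \lambda \E$.
	Modulo $\lambda$, the $p$-th power of a series is taken term by term.
	So $H_{1}^{\pm 1} \in \E^{+} + \mu \E$.
	As $D \eta / \eta \equiv D H_{1} / H_{1} \pmod{\mu}$,
	the left-hand side of \eqref{Eq:Derivative} is congruent modulo $p \mu$ to an element of $p \E^{+}$.
	The coefficient of $U^{- b - 1}$ in an element of $p \E^{+}$ has valuation at least $1 + (b + 1) r > 2$.
	Thus the left-hand side contributes zero modulo $p \mu$.

	On the right-hand side, $G_{0} D G_{2} / G_{2}$ and $G_{0} D u / u$
	have no terms of degree less than $- b$, so they contribute nothing.
	Next, $f = (U + x_{0})^{p a} - x_{0}^{p a} + \lambda^{p} U$ and $p D y / y = D f / f$.
	Therefore
		\[
				\frac{D y}{y}
			\equiv
				\frac{
					a (D x_{0}) \bigl( (U + x_{0})^{m} - x_{0}^{m} \bigr) + \lambda^{p - 1} (D \lambda) U
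				}{f}
			\pmod{p^{2}}.
		\]
	Divide the numerator and the denominator by $U^{m + 1}$.
	We have $v_{r}(x_{0} U^{-1}) = \delta - r > 0$ and $v_{r}(\lambda^{p} U^{- m}) = 1 > \delta - r$.
	So $D y / y$ is the sum of $a (D x_{0}) U^{-1}$ and an element with $v_{r} > \delta - r$.

	We claim that $v_{r}(G_{1} - 1) > \delta - r$, so that also $v_{r}(D G_{1} / G_{1}) > \delta - r$.
	Since $v(x - x_{0}) \ge \delta$ for all roots $x$ of $f$, only the coefficient of $U^{-1}$ is in question.
	Up to sign, it is a sum of traces of elements $x - x_{0}$ from $R'(x)$ to $R'$.
	We must show that such a trace has valuation greater than $\delta$,
	and we may assume that $v(x - x_{0}) = \delta$.
	The element $\xi = (x / x_{0})^{a}$ satisfies
		\[
			\xi^{p} - 1 = \frac{x - x_{0}}{x_{0} + \pi}.
		\]
	By \eqref{Eq:Order}, this has valuation $\delta - v(\pi) < 1$.
	Hence $v(\xi - 1) = (\delta - v(\pi)) / p$.
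	The integer $(\delta - v(\pi)) / v(\pi')$ is prime to $p$, so $p$ divides $[R'(x) : R']$.
	All conjugates of the unit $(x - x_{0}) / x_{0}$ have the same residue in $k$.
	Its trace therefore has positive valuation, and the claim follows.

	We conclude that the right-hand side contributes
	$a D x_{0}$ times the coefficient of $U^{- b}$ in $G_{0}$,
	plus an element of valuation greater than $\delta - r + (b + 1) r = 1 + \delta$.
	Since $p \nmid a$, the total has valuation $1 + \delta$.
	By \eqref{Eq:Order}, it is non-zero modulo $p \mu$.
	This is the desired contradiction.
\end{proof}


\section{Covers of projective curves}
\label{Sect:Global}

Sa\"{\i}di stated his conjecture for smooth projective curves.
The passage to this setting is given by the following local-global principle
(\cite[Proposition 1.2.4]{Sai12}).
Let $\mathcal{X}$ be a smooth projective curve over $R$
and $Y \to X$ a Galois cover of its special fiber.
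Suppose that, at each branch point, we are given a Galois cover
of the completed local ring of $\mathcal{X}$ lifting the cover induced by $Y$.
Then there is a Galois cover of $\mathcal{X}$, unique up to isomorphism,
that lifts $Y$ and induces the given local covers.

\begin{prop}
	\label{Prop:Global}
	Let $Y \to X$ be a cyclic cover of degree $N$ of smooth projective curves over $k$.
	\begin{enumerate}
		\item \label{Ass:Global:Tower}
			Let $\mathcal{Y}_{0} \to \mathcal{X}$ be a smooth lift over $R \ni \zeta_{N}$
			of a subcover $Y_{0} \to X$,
			and assume that the branch points of its generic fiber are rational.
			Let $p^{s}$ be the largest power of $p$ dividing the degree of $Y \to Y_{0}$.
			Then $\mathcal{Y}_{0}$ is dominated by a smooth lift of $Y \to X$ over $R[\pi^{1 / p^{s}}]$.
		\item \label{Ass:Global:Cyclotomic}
			If no subcover is prescribed, $Y \to X$ has a smooth lift over $W[\zeta_{N}]$.
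	\end{enumerate}
\end{prop}

\begin{proof}
	\ref{Ass:Global:Tower}.
	At each branch point of $Y \to X$,
	apply Assertion \ref{Ass:Main:Point} of Theorem \ref{Thm:Main} to the inertia group
	and induce to the whole group.
	The principle gives a smooth lift of $Y \to X$.
	By uniqueness, its quotient corresponding to $Y_{0}$ is the base change of $\mathcal{Y}_{0}$.

	\ref{Ass:Global:Cyclotomic}.
	Lift $X$ over $W$.
	At each branch point, run the argument of Section \ref{Sect:Reduction} with $M = k((t))$
	along the tower $W[\zeta_{p}] \subset W[\zeta_{p^{2}}] \subset \cdots$, and apply the principle.
\end{proof}

\begin{rema}
	Assertion \ref{Ass:Global:Cyclotomic} gives the ring expected in \cite[\S 1.3]{OW14}.
	So the failure of the second part of Sa\"{\i}di's conjecture is caused by prescribing the subcover.
	This failure also occurs for projective curves.
	Equation \eqref{Eq:Example} can be written as $(y / P)^{p} = 1 + \lambda^{p} (T + \beta) / P^{p}$,
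	so it defines a cover of $\mathbb{P}_{R}^{1}$ that is \'etale away from the zeros of $P$,
	including at infinity.
	This cover is a smooth lift of the subcover of degree $p$
	of the cover of $\mathbb{P}_{k}^{1}$ given by the Witt vector $(t^{- m}, 0)$.
	A smooth lift of the latter over $R'$ that dominates it
	would extend $B$ to $L_{m}$ over $R'$, by completion at $t = 0$.
	For $P = T^{q} - \pi$ and $\beta = 0$, this requires $q \mid [R' : R]$.
\end{rema}


\end{document}
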